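\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{THEOREM}{Theorem}[section]
\newtheorem{PROP}[THEOREM]{Proposition}
\newtheorem{LEMMA}[THEOREM]{Lemma}
\theoremstyle{definition}
\newtheorem{DEF}[THEOREM]{Definition}
\theoremstyle{remark}
\newtheorem{REMARK}[THEOREM]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\sD}{\mathsf D}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}

\title[Stable collapse of hyperelastic matter]{Stable gravitational collapse without symmetry for hyperelastic matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

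\begin{document}

\begin{abstract}
We prove that gravitational collapse occurs for an open set of initial data, with no symmetry assumption, for a self-gravitating hyperelastic body surrounded by vacuum. The strain energy belongs to an explicit family of polyconvex, isotropic functions with a stress-free natural state. The motion is classical until the density becomes infinite at a single point. Near that point the body follows a concentrating family of static solutions, and the maximal density grows like $(T-t)^{-6/a}$ with $a\approx1.017$, much faster than the self-similar rate $(T-t)^{-2}$.
\end{abstract}

\maketitle

\section{Introduction}

An isolated elastic body $\cB(t)$ moving in its own gravitational field is governed by the system
\begin{equation}\label{e:Euler}
\begin{cases}
\p_t\rho+\diver(\rho\mathbf u)=0 &\text{in }\cB(t),\\
\rho(\p_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)=\diver\mathsf T-\rho\nabla\Phi &\text{in }\cB(t),\\
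\Delta\Phi=4\pi\rho\ \text{ in }\R^3,\quad \Phi\to0\text{ at infinity},\\
\mathsf T\mathbf n=0&\text{on }\p\cB(t),
\end{cases}
\end{equation}
for the density $\rho$, velocity $\mathbf u$ and Cauchy stress $\mathsf T$. The gravitational constant has been set to $1$.

Jang and Leslie \cite{JL1} showed that \eqref{e:Euler} admits finite-time collapse. Their solutions are spherically symmetric and separable, so they do not tell us whether collapse survives a perturbation of the data. Our goal is to exhibit a collapse that survives \emph{every} small perturbation.

\subsection{Reference Configuration and Compatible Data}
The reference body is the closed unit ball $\cB$, with reference density $1$. A motion is a family of orientation-preserving embeddings $x(t,\cdot):\cB\to\R^3$, and $\rho(t,x(t,X))=1/\det Dx(t,X)$. For a hyperelastic body with strain energy $W$, the system \eqref{e:Euler} reads
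\begin{equation}\label{e:Lag}
x_{tt}=\diver DW(Dx)-\int_\cB\frac{x(X)-x(X')}{|x(X)-x(X')|^3}\dd X'\ \text{ in }\cB,\qquad DW(Dx)X=0\ \text{ on }\p\cB .
\end{equation}

\begin{DEF}
Let $(x_0,x_1)\in H^{N+1}(\cB)\times H^N(\cB)$, with $x_0$ an orientation-preserving embedding. The equation in \eqref{e:Lag} determines $\p_t^jx|_{t=0}$ for $j\le N+1$. The data are \emph{compatible} if the time derivatives of the boundary condition of orders $0,\dots,N-1$ hold at $t=0$.
\end{DEF}

Compatibility is necessary for a solution of this regularity to exist, so the compatible data form the phase space of the problem.

\subsection{Constitutive Assumptions}
Let $\lambda_1,\lambda_2,\lambda_3$ be the singular values of $F$, and let $J=\det F>0$. For $p$ large and $0<\kappa\le1/p$ we take
\begin{equation}\label{e:W}
W(F)=\Big(\frac{|F|^2}{3J^{2/3}}\Big)^5+\frac J{\sqrt p}\Big(\frac{\lambda_1^{-p}+\lambda_2^{-p}+\lambda_3^{-p}}3\Big)^{3/p}+\kappa(J-\log J).
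\end{equation}
The first two terms measure change of shape and the third measures change of volume. The function $W$ is real-analytic, objective and isotropic. It is minimal at $F=I$ and tends to infinity as $J\to0$.

It is also polyconvex. Indeed, $|F|^2J^{-2/3}$ has positive definite Hessian as a function of $(F,J)$, and the second term is a multiple of $\|\operatorname{cof}F\|_p^3/J^2$, with $\|\cdot\|_p$ the Schatten norm. In particular, $W$ is strongly elliptic at every $F$. Finally, $D^2W(I)$ is positive definite on symmetric matrices.

The term $\kappa J$ is a null Lagrangian and affects only the boundary condition. The interior equation is therefore invariant under $x\mapsto\e^3x(t/\e^3,X/\e)$, which is the scaling of an isothermal gas.

\subsection{The Function $P$ and the Static Solution}
As in \cite{Sid,JL1}, spherically symmetric motions $x=\phi(t,R)X/R$, $R=|X|$, are described by one function of the ratio $y=R\phi_R/\phi$. Put
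\[
K(y)=y\Big(\frac{2+y^{-p}}3\Big)^{3/p},\qquad P(y)=\frac{\mathrm d}{\mathrm dy}\Big[\Big(\frac{y^2+2}{3y^{2/3}}\Big)^5+\frac{K(y)}{\sqrt p}\Big]+\kappa\Big(1-\frac1y\Big).
\]
With $s=\log R$ and $m=\frac{4\pi}3R^3$, the interior equation becomes
\begin{equation}\label{e:rad}
\phi\,\phi_{tt}=\p_sP(y)+3P(y)-m/\phi .
\end{equation}
In Section \ref{s:static} we construct a smooth static solution $Q(X)=\f(R)X/R$ on $\R^3$, with $\f'(0)=1$ and $\f\sim c_0R^3$ at infinity. We write $Q_\e(X)=\e^3Q(X/\e)$; its central density is $\e^{-6}$. We let $a$ be the smaller root of
\begin{equation}\label{e:a}
a(3-a)=3P(3)/P'(3).
\end{equation}
The right side tends to $1188/589$ as $p\to\infty$, so $1.01<a<1.02$ for large $p$.

\subsection{Main Result and Relation to Existing Literature}

\begin{THEOREM}\label{t:main}
Let $W$ be given by \eqref{e:W}, with $p$ sufficiently large and $0<\kappa\le1/p$. There exist an integer $N$, a number $\beta>0$, smooth compatible data $(x_0^*,x_1^*)$, and a neighborhood $\mathcal U$ of these data in $H^{N+1}\times H^N$ with the following property. For all compatible data in $\mathcal U$, the solution $x\in\bigcap_{j\le N+1}C^j([0,T);H^{N+1-j})$ of \eqref{e:Lag} has a finite lifespan $T$, and:
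\begin{enumerate}
\item For some $c>0$, $\ \max\rho(t)=(c+o(1))(T-t)^{-6/a}$ as $t\to T$.
\item Let $\e(t)=(\max\rho(t))^{-1/6}$. There are points $\xi(t)$ and rotations $O(t)$, both convergent as $t\to T$, such that
\[
\big|Dx(t,X)-O(t)DQ_{\e(t)}(X-\xi(t))\big|\le C\big(\e(t)+|X-\xi(t)|\big)^{2+\beta},\qquad X\in\cB .
\]
\item The maps $x(t)$ converge in $C^1_{\rm loc}(\cB\setminus\{\xi(T)\})$. The limiting density is singular at one interior point $x_*$ only, where $\rho(T,x)\sim\frac{3P(3)}{4\pi}|x-x_*|^{-2}$.
\end{enumerate}
\end{THEOREM}

Since $|DQ_\e(X)|\approx(\e+|X|)^2$, the error in (2) is of lower order near the singularity. We know of no earlier proof that a gravitational collapse is stable outside a symmetry class, either for an elastic solid or for a gas with pressure.

The closest results for elastic matter concern separable motions. Sideris \cite{Sid} constructed these without gravity. Calogero \cite{Cal} found self-gravitating expanding ones and gave numerical evidence for collapse. Jang and Leslie \cite{JL1} constructed collapsing ones when $W$ is homogeneous of degree $-1$. They later proved codimension-one radial stability of self-similar expansion \cite{JL2}.

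More is known for gases. Collapsing solutions of the Euler--Poisson system were constructed by Guo, Had\v zi\'c and Jang \cite{GHJ1,GHJ2}, by these authors with Schrecker \cite{GHJS1}, and for white dwarfs by Chen and Lin \cite{CL}. The Larson--Penston solution is nonlinearly stable under \emph{radial} perturbations \cite{GHJS2}. Numerical work indicates that it is unstable under nonradial ones \cite{HM}, and separable collapse of a gas has infinitely many growing modes (see \cite{CL}). For stability of implosions without gravity, see \cite{CSV}.

Our collapse is not self-similar. Because the material stiffens under shear, $Q$ approaches the singular static solution $Q_0(X)=c_0R^2X$ monotonically, and
\[
Q_\e\approx(1+c\,\e^aR^{-a})\,Q_0\qquad\text{for }R\gg\e .
\]
Seen from far away, $\e^a$ is simply the amplitude of a linear wave on $Q_0$. It can pass through zero at nonzero speed, which is an open condition, and at that moment the core has collapsed. The core stays nearly static throughout, since waves cross it in a time $\e^3\ll T-t$.

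Concentration of a static solution with a non-oscillatory tail is the Type II mechanism of Herrero and Vel\'azquez \cite{HV}. It was developed for dispersive equations by Merle, Rapha\"el and Rodnianski \cite{MRR} and Collot \cite{Col}, and for a quasilinear wave equation by Bahouri, Marachli and Perelman \cite{BMP}. Those works assume symmetry. We borrow from them the expansion of the data in growing tails and the idea of measuring the scale far from the core. Planar systems for static elastic balls appear in \cite{ACL}. The main work here is the nonradial analysis of $Q$, and an energy method that controls the quasilinear system as $\e\to0$.

\begin{REMARK}
The theorem concerns the particular materials \eqref{e:W}, whose scaling differs from that in \cite{JL1}. The exponent $5$ places $a$ in $(1,\frac32)$. The second term of $W$ contributes little stress, but it strongly resists shear within the spheres $R=\text{const}$. No mass is concentrated at $x_*$ at time $T$, as in the Larson--Penston collapse.
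\end{REMARK}

\begin{REMARK}
The data $(x_0^*,x_1^*)$ are spherically symmetric, but $\mathcal U$ contains nonsymmetric compatible data, including data with angular momentum. To obtain some, solve backward from $(x_0^*,x_1^*)$ for a short time. Then solve forward with an added small smooth body force, compactly supported in that time interval.
\end{REMARK}

\section{The Static Solution}\label{s:static}

In Sections \ref{s:static} and \ref{s:lin}, $o(1)$ refers to $p\to\infty$ and is uniform for $1\le y\le3$.

\subsection{Estimates on $P$}
Write $P=P_0+P_1$, where $P_1=p^{-1/2}K'+\kappa(1-1/y)$ and $P_0$ is a positive multiple of $(y^2+2)^4(y^2-1)y^{-13/3}$. Put $h=P/P'$ and $h_0=P_0/P_0'$.

\begin{LEMMA}\label{l:P}
On $[1,3]$ and for large $p$, we have $P'\ge P_0'>0$, $P=P_0+o(1)$, $h=h_0+o(1)$, and
\[
h_0\le h_0(3)=\tfrac{396}{589}<\tfrac{2.7}4,\qquad h_0\le\tfrac12y(y^2-1),\qquad h'\ge1-\tfrac y2 .
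\]
Moreover, for $1<y\le3$,
\begin{equation}\label{e:elem}
\frac{9y}{y^2-1}>9-2y,\qquad\frac{9y}{y^2-1}>2.7+\frac{15(5-2y)^2}{y^2(7-y)} .
\end{equation}
\end{LEMMA}

\begin{proof}
With $v=y^2$ and $n=17v^2-25v+26$, we compute
\[
h_0=\frac{3y(v+2)(v-1)}n,\qquad h_0'=\frac{3(17v^4-92v^3+207v^2+28v-52)}{n^2}.
\]
Since $17v^2-92v+207>82$, we have $h_0'>0$. Since $n-6(v+2)=(v-1)(17v-14)\ge0$, the second bound on $h_0$ holds.

For $y\le2$ we have $1-\frac y2\le\frac{4-v}6$. With $k=v-2$,
\[
6n^2\big(h_0'-\tfrac{4-v}6\big)=2752-304k-1772k^2+1213k^3+1190k^4+289k^5 .
\]
This is clearly positive for $k\ge0$. It is positive on $[-1,0]$ because there $289k^5-304k\ge0$ and $1213k^3+1190k^4>-150$. Hence $P_0P_0''/P_0'^2=1-h_0'<y/2$ on $[1,3]$.

Next put $\zeta=1/(2y^p+1)\le\frac13$. Then
\begin{equation}\label{e:K}
K'=\frac Ky(1-3\zeta)\in[0,1],\qquad K''=\frac{3K}{y^2}\,\zeta\big(p-1-(p-3)\zeta\big)\ge\frac{2p\zeta K}{y^2},
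\end{equation}
and $K''$ is decreasing. So $P_1$ is nonnegative, increasing, concave and $o(1)$, and $P_1'=o(1)$ away from $y=1$. This gives $0\le h\le h_0+o(1)$, then $h=h_0+o(1)$, and also $1-h'=PP''/P'^2\le y/2$.

The first inequality in \eqref{e:elem} is $(y-\frac52)^2(2y+1)+\frac{11}4-\frac y2>0$. For the second, call the last fraction $A$. If $y\le1.9$, then $(y-1)(5-2y)/y^2\le\frac9{20}$ and $\frac{5-2y}{7-y}\le\frac12$. Thus $A\le\frac{27}{8(y-1)}$, and
\[
\frac{9y}{y^2-1}-A\ge\frac9{8(y-1)}+\frac9{2(y+1)}>2.8 .
\]
On $[1.9,2.5]$ the left side of the inequality exceeds $4.2$ and $A<1.2$. On $[2.5,3]$ it is at least $3.375$ and $A<0.54$.
\end{proof}

\subsection{The Phase Plane}
For a static solution put $z=m/\f$. Then \eqref{e:rad} is equivalent to
\begin{equation}\label{e:plane}
P_s=z-3P,\qquad z_s=(3-y)z .
\end{equation}
Let $\omega=P_s/P$, so that $z=(3+\omega)P$ and $y_s=\omega h$.

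\begin{LEMMA}\label{l:Q}
There is a smooth static solution $Q$ with $\f'(0)=1$, along which $y$ increases from $1$ to $3$ and
\begin{equation}\label{e:omega}
3-y<\omega<\min(2,6-2y).
\end{equation}
As $R\to\infty$, $3-y=c_1R^{-a}+O(R^{-3/2})$ with $c_1>0$, and this expansion may be differentiated in $s$.
\end{LEMMA}

\begin{proof}
The point $(y,z)=(1,0)$ is a saddle of \eqref{e:plane} with eigenvalues $-3$ and $2$. On its unstable manifold, $y$ and $z$ are analytic functions of $R^2$. We normalize $z\sim\frac{4\pi}3R^2$, and then $\f=m/z$ defines a smooth $Q$. We have $\omega\to2$ as $R\to0$, and
\[
\omega_s=(3+\omega)(3-y-\omega).
\]
As long as $y_s>0$, the identity $(\omega+y-3)_s=-(3+\omega)(\omega+y-3)+y_s$ gives $\omega>3-y$, so $\omega$ decreases. On the line $\omega=6-2y$, $y<3$, we have $(\omega+2y)_s=(3-y)(4h-3-\omega)<0$. The orbit therefore stays in the region \eqref{e:omega} and tends to $(y,\omega)=(3,0)$.

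By \eqref{e:a}, this point is a node with eigenvalues $-a$ and $a-3$. The fast direction is $\omega=\frac3a(3-y)$, which lies outside \eqref{e:omega}. So the orbit enters along the slow direction. The expansion follows because $3-a$ and $2a$ exceed $\frac32$.
\end{proof}

It follows that $\det DQ=y(\f/R)^3$ is strictly increasing in $R$. For $R\ge\e$,
\begin{equation}\label{e:logJ}
\log\det DQ_\e=\log(3c_0^3)+6\log R+c_2\e^aR^{-a}+O\big((\e/R)^{3/2}\big),
\end{equation}
where $c_0=4\pi/(9P(3))$ and $c_2=(\frac3a-\frac13)c_1>0$. We also set
\[
Z_\e=\e\p_\e Q_\e=(3-y(R/\e))\,Q_\e .
\]

\section{The Linearized Problem}\label{s:lin}

\subsection{Norms and the Gravitational Term}
Given $\e$ and $\xi$, put
\[
\sigma=(\e^2+|X-\xi|^2)^{1/2},\qquad\sD=\sigma^{-2}D .
\]
We write $\|\cdot\|$ for the norm of $L^2(\mathrm dX)$. For $\varrho\ge\e$, let $\langle g\rangle_\varrho$ be the $L^4$ mean of $g$ over the shell $\{\varrho/2<\sigma<2\varrho\}$, and let
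\[
[u]_\varrho=\varrho^{-2}\langle Du\rangle_\varrho+\varrho^{-1}\langle D^2u\rangle_\varrho .
\]
This controls $|\sD u|$ pointwise on the shell. For a vector field $u$ and a scalar $\psi$, define
\[
\|u\|_\beta^4=\int\big(\varrho^{-\beta}[u]_\varrho\big)^4\frac{\mathrm d\varrho}\varrho,\qquad
\|(u,\psi)\|_\beta^4=\|u\|_\beta^4+\int\big(\varrho^{3-\beta}[\psi]_\varrho\big)^4\frac{\mathrm d\varrho}\varrho .
\]
The domain is $\R^3$ or $\cB$; on $\cB$ we take $\varrho\le1$. In double integrals, $\triangle u=u(X)-u(X')$ and $\sigma_+=\max(\sigma(X),\sigma(X'))$.

\begin{LEMMA}\label{l:grav}
Suppose $|\triangle x|\approx\sigma_+^2|X-X'|$. Let $\varpi(\sigma)>0$ be nonincreasing with $\varpi(\sigma)\lesssim\varpi(2\sigma)$, and put $\mathcal Ku=\int\varpi(\sigma_+)|\triangle u||\triangle x|^{-3}\dd X'$. Then
\[
\Big(\iint\varpi(\sigma_+)^2\frac{|\triangle u|^2}{|\triangle x|^3}\Big)^{1/2}+\|\sigma^3\mathcal Ku\|+\sup_\varrho\varrho^{9/2}\langle\mathcal Ku\rangle_\varrho\lesssim\|\varpi\,\sD u\| .
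\]
\end{LEMMA}

\begin{proof}
Take dyadic shells of radii $\varrho_k$ and volumes $\approx r_k=\varrho_k^3$. Let $g_k$ be the $L^2$ norm of $\varpi\sD u$ on the $k$th shell. For neighboring shells, rescale and use $\|u(\cdot+v)-u\|_{L^2}\lesssim|v|\|Du\|_{L^2}$ and $\|u(\cdot+v)-u\|_{L^4}\lesssim|v|^{1/4}\|Du\|_{L^2}$.

For separated shells $k'<k$ we have $|\triangle x|\approx r_k$. By the Poincar\'e inequality, the $L^4$ mean of $\varpi(\sigma_+)|\triangle u|$ is $\lesssim\sum_{k'\le l\le k}r_l^{1/2}g_l$. Such a pair contributes at most $C(r_{k'}/r_k)\sum_{k'\le l\le k}g_l^2$ to the double integral. In the same way $r_k^{3/2}\langle\mathcal Ku\rangle_{\varrho_k}\lesssim\sum_l2^{-|k-l|}g_l$. Summing gives the three bounds.
\end{proof}

The potential energy is
\[
\cV(x)=\int W(Dx)\dd X-\frac12\iint|\triangle x|^{-1}\dd X\dd X' .
\]
Its second variation $B$ annihilates constants. For the deformations we consider, $|B(u,u)|\lesssim\|\sD u\|^2$ by Lemma \ref{l:grav}. For a cutoff $\chi$, direct expansion gives the localization formula
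\begin{equation}\label{e:IMS}
\big|B(\chi u,\chi u)-B(u,\chi^2u)\big|\lesssim\int|\sD\chi|^2|u|^2+\iint\frac{|\triangle\chi|^2|u(X)||u(X')|}{|\triangle x|^3}.
\end{equation}

\subsection{Statement of the Linear Results}
For the rest of this section the domain is $\R^3$, $\e=1$, $\xi=0$, and we omit the null Lagrangian $\kappa J$. Let $B$ be the second variation at $Q$. We denote by $\p$ the derivative with respect to $\e$ at $\e=1$ along the family $Q_\e$, with $X$ and $u$ fixed.

Let $\mathcal H=\{u:\sD u\in L^2\}/\text{constants}$. If $\bar u$ is the mean of $u$ on the unit ball, Hardy's inequality gives
\begin{equation}\label{e:Hardy0}
\|\sigma^{-3}(u-\bar u)\|\lesssim\|\sD u\| .
\end{equation}
Hence $C_c^\infty$ is dense in $\mathcal H$.

In terms of $\Psi=\Phi\circ x$ and $F=Dx$, the interior equation is the local system
\begin{equation}\label{e:local}
\diver DW(F)-F^{-T}D\Psi=x_{tt},\qquad\diver(JF^{-1}F^{-T}D\Psi)=4\pi .
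\end{equation}
Let $\mathbf L=(\mathbf L_1,\mathbf L_2)$ be the linearization of the left sides at $(Q,\Psi_Q)$, where $\Psi_Q$ is the radial potential of $Q$. Let $\mathcal N$ be the space of solutions of $\mathbf L\mathbf w=0$ generated by the symmetries: addition of constants, rotation, translation of $X$, and change of $\e$.

\begin{PROP}\label{p:lin}
For large $p$ there are $c>0$ and $0<\beta<0.01$ such that the following hold.
\begin{enumerate}
\item[(a)] $B(u,u)\ge c\|\sD u\|^2$ on $\mathcal H$.
\item[(b)] If $u_n\rightharpoonup0$ in $H^1$ with supports in a fixed ball, then $\liminf\big((6-c)B+\p B\big)(u_n,u_n)\ge0$.
\item[(c)] The self-adjoint operator on $L^2$ defined by $B$ has no eigenvalues.
\item[(d)] For compactly supported $\mathbf w\in W^{2,4}$,
\[
\inf_{\mathbf k\in\mathcal N}\|\mathbf w-\mathbf k\|_\beta^4\lesssim\int\varrho^{-4\beta}\big(\varrho^3\langle\mathbf L_1\mathbf w\rangle_\varrho+\langle\mathbf L_2\mathbf w\rangle_\varrho\big)^4\frac{\mathrm d\varrho}\varrho .
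\]
\end{enumerate}
\end{PROP}

We first reduce (d) to a Liouville theorem. The system $\mathbf L$ is elliptic, with triangular principal symbol. Divide the displacement by $\sigma^3$ and multiply $\mathbf L_1$ by $\sigma^3$. By Lemma \ref{l:Q}, the coefficients in the variables $(s,X/R)$ then converge with all derivatives as $s\to\infty$. By the theorem of Lockhart and McOwen \cite{LM}, such an operator is Fredholm from $e^{\beta s}W^{2,4}$ to $e^{\beta s}L^4$ for all $\beta$ outside a discrete set. So (d) follows from:
\begin{enumerate}
\item[(d$'$)] \emph{For small $\beta>0$, every solution of $\mathbf L\mathbf w=0$ with $\|\mathbf w\|_\beta<\infty$ belongs to $\mathcal N$.}
\end{enumerate}

\subsection{The Second Variation}
Put $r=\f(R)$ and $G=Du\,(DQ)^{-1}$. We use an orthonormal frame whose first vector is $e_R=X/R$; the index $b$ runs over $2,3$. Let $H$ be the tangential $2\times2$ block of $G$, with trace-free symmetric part $H^\circ$ and antisymmetric part $H^-$. Put
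\[
\Xi=G_{11}-\tfrac12\tr H,\qquad\Sigma_b=G_{1b}+G_{b1}.
\]
The principal Kirchhoff stresses $k_i=\lambda_i\p W/\p\lambda_i$ along $Q$ are $k_1=y(P-\kappa)$ and $k_2=k_3=-\frac12(k_1+3\kappa)$. The formula for the Hessian of an isotropic function \cite[Section 6.1]{Og} gives $D^2W(DQ)(Du,Du)=q(G)$, where
\begin{equation}\label{e:q}
\begin{split}
q={}&P'(y\Xi)^2+S|\Sigma|^2+M|H^\circ|^2+k_1(\Xi^2-G_{11}^2)\\
&+k_2\big(|H^-|^2-\tfrac12(\tr H)^2\big)+\sum_b\big((k_1-k_2)G_{b1}^2-2k_2G_{1b}G_{b1}\big).
\end{split}
\end{equation}
The moduli are
\begin{align*}
S&=\frac{k_1-k_2}{y^2-1}=\frac{3yP}{2(y^2-1)}-\frac{3\kappa}{2(y+1)},\\
M&=(\lambda_2\p_{\lambda_2}-\lambda_3\p_{\lambda_3})k_2-k_2=\tfrac32\sqrt p\,K(1-\zeta)+M_0,
\end{align*}
where $M_0$ and $\p_sM_0$ are bounded uniformly in $p$. Note that $S\ge S_0:=3yP_0/(2(y^2-1))$, which is smooth and positive on $[1,3]$.

\begin{LEMMA}\label{l:mod}
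Along $Q$,
\[
(P')_s\le yP',\quad S_s\le yS+O(\kappa),\quad\min(M,\,2yM-M_s)\gtrsim\sqrt p,\quad y_s^2(S-S_0)=o(1).
\]
\end{LEMMA}

\begin{proof}
First, $(P')_s/P'=\omega(1-h')\le y$. Next, the logarithmic $s$-derivative of $yP/(y^2-1)$ is
\[
\omega\Big(1-\frac{h(y^2+1)}{y(y^2-1)}\Big).
\]
This is at most $y$ if $y\ge2$. If $y\le2$, integrating $h'\ge1-y/2$ gives $h\ge\frac14(y-1)(3-y)$. The bound then reduces to $(y-1)^2(y+3)\ge0$.

The logarithmic $s$-derivative of $K(1-\zeta)$ is $\omega h(1-3\zeta+p\zeta)/y$. By \eqref{e:K}, the part $p^{-1/2}K'$ of $P$ contributes at most $\frac12$ to $hp\zeta/y$. The rest of $P$ contributes $O\big((y-1)\min(\sqrt p,p\zeta)\big)=o(1)$. So the derivative is at most
\[
1+2h_0/y+o(1)\le\min(y^2,1+1.35/y)+o(1)\le\tfrac32y+o(1),
\]
which proves the claim on $M$. Finally, $y_s\lesssim(y-1)+p^{-1/2}$ and $S-S_0\lesssim p^{-1/2}\min(p,(y-1)^{-1})$.
\end{proof}

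Gravity can be written in local form. We have $B(u,u)=\min_\psi\cQ(u,\psi)$, where
\[
\cQ(u,\psi)=\int\big[q(G)+\nabla^2\Phi(u,u)+2u\cdot\nabla\psi\big]\dd X+\frac1{4\pi}\int|\nabla\psi|^2\dd x
\]
and $\nabla$ is the gradient in $x=Q(X)$. If $\mathbf L(u,\psi_1)=0$, then $(u,\psi_1-u\cdot\nabla\Phi)$ is a critical point of $\cQ$. In the situation of (d$'$), this critical point is smooth and satisfies $|G|+|u|/r+|\psi|+r|\nabla\psi|\lesssim R^\beta$ at infinity.

All these forms are invariant under $O(3)$, so we may separate the angular degrees $\ell$. Below, $Y$ is a spherical harmonic of mean square $1$ and $L=\ell(\ell+1)$. For $u=rw(s)Ye_R$ and a potential $\psi(s)Y$, we have $y\Xi=w_sY$. Integration by parts and \eqref{e:plane} give
\begin{equation}\label{e:Qrad}
\cQ=\int\big[P'w_s^2+(LS-z)w^2\big]\dd m+\int r\Big[\frac{\Theta^2}y+Ly\psi^2\Big]\dd s,\qquad\Theta=\psi_s+3zw .
\end{equation}
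Here $\mathrm dm=3m\dd s=3zr\dd s$. We will use the Hardy inequality
\begin{equation}\label{e:Hardy}
\int Aw_s^2\dd m\ge\int\big(k_s+3k-k^2/A\big)w^2\dd m,
\end{equation}
which holds for functions $A>0$ and $k$ by completing the square. In particular $\int w_s^2\dd m\ge\frac94\int w^2\dd m$. The same is true with both integrals restricted to a region $R>R_*$.

\subsection{Radial and Rotational Modes}
For $\ell=0$ the minimum over $\psi$ has $\Theta=0$. Take $k=2P$ and $A=0.9P'$ in \eqref{e:Hardy}. Since $4h\le2.7$ and $z\ge3P$, we get $B\ge0.1\int P'w_s^2\dd m$, which gives (a). The regular solutions of the radial equation are the multiples of $Z_1$, which gives (d$'$).

For $u=w(s)\,\mathbf e\times Q$, with $\mathbf e$ a constant vector, the density is unperturbed and $w=1$ is a solution. So $B$ is a positive multiple of $\int Sw_s^2\dd m$, and both (a) and (d$'$) follow.

\subsection{Dipole Modes}
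The remaining fields with $\ell=1$ are $u=UYe_R+V\nabla_{\mathbb S^2}Y$. Put
\[
d=\frac{U-V}r,\quad e=V_r,\quad f=U_r,\quad\cJ=\int_r^\infty\frac d{r^2}\dd m,\quad\bar n=\frac1m\int_0^r\frac{U+2V}3\dd m .
\]
Then $(rd)_r=f-e$. The multipole expansion gives the potential
\begin{equation}\label{e:dipot}
\psi=\big(\tfrac23r\cJ-m\bar n/r^2\big)Y .
\end{equation}
This also holds in the situation of (d$'$), where the harmonic function $rY$ grows too fast to appear. Substituting and integrating by parts, we find
\begin{equation}\label{e:B1}
B=\int\big[q_1(d,e,f)-\tfrac23zd^2\big]\dd m-\frac43\int m(f+2e)\cJ\dd r,
\end{equation}
\[
q_1=y^2P'(f-d)^2+2S(d+e)^2-2k_1fd+(k_1-2k_2)d^2+2(k_1-k_2)e^2-4k_2de .
\]

\subsubsection{Reduction to a Local Form}
We use a Jacobi-type substitution. Translation of $X$ gives the solution $U=\f'$, $V=\f/R$, for which
\[
d_0=\frac{y-1}R,\qquad e_0=\frac{y-1}{yR},\qquad\cJ_0=\frac{3m}{2Rr^2}.
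\]
Write $\mathbf v=(\cJ,d,e,f)$, $\alpha=\cJ/\cJ_0$, and $\mathbf v=\alpha\mathbf v_0+(0,\tilde d,\tilde e,\tilde f)$. The relations $\cJ_r=-m_rd/r^2$ and $(rd)_r=f-e$ become
\begin{equation}\label{e:constr}
\alpha_s=-2R\tilde d,\qquad y(\tilde f-\tilde e)=\tilde d_s+(2-y)\tilde d .
\end{equation}

Let $\mathfrak b$ be the bilinear integrand of \eqref{e:B1} with respect to $\mathrm dm$. Pointwise,
\[
\mathfrak b(\mathbf v,\mathbf v)=\mathfrak b(\mathbf v-\alpha\mathbf v_0,\mathbf v-\alpha\mathbf v_0)+\mathfrak b(\mathbf v_0,2\alpha\mathbf v-\alpha^2\mathbf v_0).
\]
The vector $2\alpha\mathbf v-\alpha^2\mathbf v_0$ satisfies both relations once $4R\tilde d^2/y$ is added to its $e$ component. After this correction, its pairing with $\mathbf v_0$ integrates to zero. The coefficient of $e$ in $\mathfrak b(\mathbf v_0,\cdot)$ is $(2k_1-2yk_2-\frac23yz)/R$. Hence
\[
B=\tilde B:=\int\big[q_1(\tilde d,\tilde e,\tilde f)+(2z-8k_1/y+8k_2)\tilde d^2\big]\dd m .
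\]

\subsubsection{Positivity}
We drop the tildes in this paragraph. Up to $O(\kappa)(d^2+e^2+f^2)$, the integrand is
\[
y^2P'(f-d)^2+2S(d+e)^2+P\big[3ye^2-2yd(f-e)+(2\omega-2-2y)d^2\big].
\]
By \eqref{e:constr},
\[
\int P\big[2yd(f-e)+(2y+\omega-1)d^2\big]\dd m=0=\int\big[2yd(f-e)+(2y-1)d^2\big]\dd m .
\]
Adding twice the first identity turns the bracket into
\[
3ye^2-2yde+2yd(f-d)+4(\omega+y-1)d^2 .
\]
Complete the squares, using half of $y^2P'(f-d)^2$. The remaining coefficient of $Pd^2$ is $4(\omega+y-1)-y/3-2h$, which exceeds $5$ by \eqref{e:omega}. The second identity gives $\int d^2\dd m\lesssim\int[(f-d)^2+(d+e)^2]\dd m$, so the $O(\kappa)$ error can be absorbed. We conclude that
\begin{equation}\label{e:dipole}
\tilde B\ge\int\big[c(\tilde d^2+\tilde e^2+\tilde f^2)+5P\tilde d^2\big]\dd m .
\end{equation}
Since $|(d_0,e_0,f_0)|\lesssim1/R$ and $\int\alpha^2\dd R\le4\int\alpha_s^2\dd R\lesssim\int\tilde d^2\dd m$, this proves (a).

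For a solution as in (d$'$), the triple $(\tilde d,\tilde e,\tilde f)$ is $O(R^\beta)$ and is critical for $\tilde B$ under the second relation in \eqref{e:constr}. For any $\chi(s)$, the triple $\mathbf v_\chi=(\chi\tilde d,\ \chi\tilde e-\chi_s\tilde d/y,\ \chi\tilde f)$ satisfies that relation too. Testing with $\mathbf v_{\chi^2}$ gives
\[
\tilde B(\mathbf v_\chi)=\int2S\chi_s^2\tilde d^2\dd m .
\]
Take $\chi=\min(1,(R_*/R)^2)$, for which all integrals converge. If $R_*$ is large, then $8S<5P$ for $R>R_*$, because $S\le\frac9{16}P$ at $y=3$. Now \eqref{e:dipole} forces $\mathbf v_\chi=0$. So $\alpha$ is constant, which proves (d$'$).

\subsection{Modes of Degree $\ell\ge2$}
Write $u=u^1e_R+u^\top$. Choose $R_*$ by $y(R_*)=y_*$, and put
\[
\mathcal R=\big(\tfrac32+2\beta\big)^2\int_{R>R_*}\Big[\frac{P'(u^1)^2+S|u^\top|^2}{r^2}\dd X+\frac{\psi^2}{4\pi y^2r^2}\dd x\Big],\qquad\cM=6\cQ+\p\cQ .
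\]
In $\p\cQ$ we regard $\psi$ as a function of $X$ and vary it by $\p\psi=-\psi$. If $\psi$ is the minimizer, this choice has no effect, and $\cM=6B+\p B$.

\begin{LEMMA}\label{l:high}
If $3-y_*$ and $\beta$ are small and $p$ is large, then on fields of degree $\ell\ge2$ both $\cQ-\mathcal R$ and $\cM$ are at least $c\big(\|G\|^2+\int|\nabla\psi|^2\dd x\big)$.
\end{LEMMA}

\begin{proof}
\emph{Step 1: removing the large coefficients.} On functions of $R/\e$ we have $\p=-\p_s$. Also $\p r=(3-y)r$ and $\p G=-(3-y)G+(y_s/y)\,G\,e_R\otimes e_R$. Therefore $6q+\p q$ equals
\[
\big(2yP'-(P')_s\big)(y\Xi)^2+(2yS-S_s)|\Sigma|^2+(2yM-M_s)|H^\circ|^2+\frac{2y_s}yS\sum_b\Sigma_bG_{b1}
\]
plus terms whose coefficients are bounded uniformly in $p$.

We apply Lemma \ref{l:mod}. In $q$ we lower $P'$ and $S$ to $P_0'$ and $S_0$. In $6q+\p q$ we lower the first two coefficients to $yP_0'$ and $yS_0$. We also replace $S$ by $S_0$ in the last term; the discarded $y(S-S_0)|\Sigma|^2$ absorbs the difference up to $o(1)|G|^2$. In the remaining elastic coefficients we use $P=P_0+o(1)$, $P_s=\omega P$ and $y_s=\omega h_0+o(1)$.

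Each of the two forms is thus at least
\[
\cQ_0+c\sqrt p\,\|H^\circ\|^2-o(1)\|G\|^2,
\]
where $\cQ_0$ has coefficients bounded uniformly in $p$. In $\cQ_0$, the entry $G_{b1}=\p_ru^\top_b$ occurs only in $G_{b1}^2$ and $G_{1b}G_{b1}$. The coefficient of $G_{1b}G_{b1}$ is a smooth function of $(y,\omega)$, so its $s$-derivative is bounded. The coefficient of $G_{b1}^2$ is at least $S_0$. For $\cM$ this holds because $(k_1-k_2)G_{b1}^2$ contributes $\frac32yP_0(2y-\omega+\omega h_0/y)\ge0$.

\emph{Step 2: radial displacements.} We claim that $\cQ_0$ is coercive, uniformly in $p$, when $u^\top=0$.

For $\cQ-\mathcal R$ we use \eqref{e:Qrad}. By \eqref{e:omega} and the first inequality in \eqref{e:elem}, $LS_0-z\ge cL$ for $L\ge6$. The $w$ term of $\mathcal R$ is absorbed by Hardy's inequality on $R>R_*$, up to a small multiple of $w^2$. The $\psi$ term is absorbed because $(\frac32+2\beta)^2/y^2<1<L$ there.

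For $\cM$ we differentiate \eqref{e:Qrad}. We have $\p w=-(3-y)w$ and $\p\Theta=-\Theta-3(5-2y)zw$. The term $2P_sww_s$ cancels $z_sw^2$ after integration by parts, and we obtain
\begin{align*}
\cM={}&\int\big[(2yP'-(P')_s)w_s^2+\big(L(2yS-S_s)-2yz\big)w^2\big]\dd m\\
&+\int r\Big[\Big(7-y+\frac{y_s}y\Big)\frac{\Theta^2}y-\frac{6(5-2y)}yzw\Theta+\Big(7-y-\frac{y_s}y\Big)Ly\psi^2\Big]\dd s .
\end{align*}
In $\cQ_0$ the two elastic moduli are replaced by $yP_0'$ and $yS_0$. Since $0\le y_s<\frac32$ and $z\le5P$, the second integral is at least
\[
-\int\frac{15(5-2y)^2}{y(7-y)}Pw^2\dd m .
\]
Apply \eqref{e:Hardy} with $A=yP_0'$ and $k=2yP$, for which $k_s+3k\ge2yz$. The total coefficient of $w^2$ is then at least
\[
(L-6)yS_0+yP_0\Big[\frac{9y}{y^2-1}-4h_0-\frac{15(5-2y)^2}{y^2(7-y)}\Big]-o(1)\ge cL,
\]
by \eqref{e:elem}. As there is a fixed margin, we can keep small multiples of $w_s^2$, $\Theta^2$ and $L\psi^2$. This proves the claim.

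\emph{Step 3: tangential displacements.} On each sphere, $u^\top$ is orthogonal to the conformal Killing fields, which have $\ell=1$. The trace-free Korn inequality on $\mathbb S^2$ gives
\[
\|u^\top/r\|+\|\nabla_{\mathbb S^2}u^\top/r\|\lesssim\|H^\circ\| .
\]
So the terms of $\cQ_0$ quadratic in $u^\top$ are at least $c\|\p_ru^\top\|^2-C\|H^\circ\|^2$. The only mixed term containing $\p_ru^\top$ is a multiple of $\nabla_{\mathbb S^2}u^1\cdot\p_ru^\top/r$. We integrate it by parts, both in $r$ and on the sphere. All mixed terms are then bounded by $C\|H^\circ\|$ times the norm controlled in Step 2. For large $p$, the term $c\sqrt p\,\|H^\circ\|^2$ absorbs these errors.
\end{proof}

This gives (a). For a solution as in (d$'$), let $\chi=\min(1,(R_*/R)^{3/2+2\beta})$ and test with $\chi^2(u,\psi)$. All integrals converge, and the result is $\cQ(\chi u,\chi\psi)=\mathcal R(\chi u,\chi\psi)$. So the solution vanishes. The proofs of (a) and (d) are complete.

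\subsection{Proof of (b) and (c)}
For $\ell\ge2$, (b) follows from Lemma \ref{l:high}. For $\ell\le1$, all terms are compact except those quadratic in $\p_ru$. Their coefficients are $y^2P'$ and $y^2S$ in $B$. In $6B+\p B$ they are $y^2(2yP'-(P')_s)$ and $y^2(2yS-S_s)$. So (b) follows from Lemma \ref{l:mod}.

Now let $u$ be an eigenfunction with eigenvalue $\lambda$. By (a), $\lambda>0$. If $\ell\ge2$ we use the virial argument. Let $B_\e$ be the form at $Q_\e$ and $u_\e=u(\cdot/\e)$. By scaling,
\[
(B_\e-B)(u_\e,u)=(\e^{-6}-1)\lambda\int u_\e\cdot u .
\]
Dividing by $\e-1$ and letting $\e\to1$ gives $(6B+\p B)(u,u)=0$. Hence $u=0$.

If $\ell\le1$, let $\mathbf f(r)$ be the one or two amplitudes of $u$. They belong to $H^1(\mathrm dr)$ near infinity, since $m_r$ has a positive limit. By \eqref{e:q}, \eqref{e:dipot} and Lemma \ref{l:Q}, the equation has the form
\[
-(\mathsf C\mathbf f_r)_r+r^{-1}\mathsf A\mathbf f_r-\lambda\mathsf N\mathbf f=O\big(r^{-2}(|\mathbf f|+|\bar n|)+|\cJ|\big).
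\]
Here $\mathsf A$ is bounded and antisymmetric. The matrices $\mathsf C$ and $\mathsf N$ are uniformly positive, with derivatives $O(r^{-4/3})$. The quantities $\bar n$ and $\cJ$ occur only for dipole modes.

Let $E=\mathsf C\mathbf f_r\cdot\mathbf f_r+\lambda\mathsf N\mathbf f\cdot\mathbf f$. We have $|\cJ(r)|\lesssim r^{-2}\sup_{r'\ge r}|\mathbf f|$. Integrate the eigenvalue equation over a ball. The internal gravitational forces cancel, so $\lambda m|\bar n|\lesssim E^{1/2}+m|\cJ|$. Consequently
\[
|E_r|\lesssim r^{-4/3}\Big(E+\sup_{r'\ge r}|\mathbf f|^2\Big).
\]
Thus $E\to0$, and $\sup_{r'\ge r}E\lesssim r^{-1/3}\sup_{r'\ge r}E$. So $\mathbf f$, $\cJ$ and $\bar n$ vanish for large $r$. They solve a linear ODE system, hence vanish identically. This proves Proposition \ref{p:lin}.

\section{Proof of Theorem \ref{t:main}}

From now on $p$ and $\kappa$ are fixed, and $u_j=\p_t^jx$. After recalling the local theory, we construct the data and set up a continuity argument with four assumptions. Section \ref{ss:prod} derives pointwise bounds from them. Sections \ref{ss:core} and \ref{ss:shape} determine the motion and the shape of the core. Section \ref{ss:energy} closes the energy estimates for the $u_j$.

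\subsection{Local Theory}\label{ss:local}
We use the following result on the traction problem with a \emph{prescribed} body force $g$; see \cite{SK,Ko}. Let $N$ be large, let the data be compatible, and let $D^2W(Dx_0)$ satisfy G\aa rding's inequality on $H^1(\cB)$. Then there is a unique local solution in $\bigcap_jC^jH^{N+1-j}$. Its norm and time of existence are controlled by the norms of the data, $\min\det Dx_0$, the G\aa rding constants, and
\begin{equation}\label{e:force}
\sup_t\sum_{j<N}\|\p_t^jg\|_{H^{N-1-j}}+\|\p_t^Ng\|_{L^2_tL^2}.
\end{equation}

Self-gravity is included in \cite{AOS} for data near the identity. For general embeddings we argue as follows. Let $g[x]$ be the integral in \eqref{e:Lag}, and let $\mathcal X$ be a smooth vector field tangent to $\p\cB$. Applying $\mathcal X$ to $g[x]$ amounts to applying $\mathcal X_X+\mathcal X_{X'}+\diver\mathcal X(X')$ to the kernel. So up to $N$ time and tangential derivatives produce kernels bounded by $|X-X'|^{-2}$ times products of difference quotients of derivatives of $x$. These give bounded terms in $L^2$. Normal derivatives are recovered from $\operatorname{curl}_xg=0$ and $\diver_xg=4\pi/J$.

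Thus all derivatives of $g[x]$ of order at most $N$ are bounded in $L^2$. For short times, \eqref{e:force} therefore exceeds its initial value by at most $1$. Also $\|g[x]-g[\tilde x]\|\lesssim\|x-\tilde x\|_{H^1}$. Iteration on the force is then bounded in the high norm and contracts in the energy norm, and it gives the local solution of \eqref{e:Lag}.

The solution continues as long as $x$ stays uniformly bi-Lipschitz, G\aa rding's inequality holds uniformly, and the norms $\|u_j\|_{W^{2,4}}$ for $j\le N-2$, $\|u_j\|_{H^1}$ for $j\le N$, and $\|u_{N+1}\|$ stay bounded. Indeed, the remaining norms are then bounded by elliptic regularity, using induction on the number of spatial derivatives.

\subsection{Parameters and Initial Data}
Put $\nu=3/(2a)\in(1.47,1.5)$ and $\theta=(6-c)/a$, with $c<1$ as in Proposition \ref{p:lin}. Fix $\gamma\in(1,2)$ with $\theta/2<1+\gamma<3/a$. Then fix $N\ge20$ so that
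\begin{equation}\label{e:N}
2\big(N+\gamma(N-8)-\nu\big)>(N+\tfrac12)\theta+2 .
\end{equation}
We next choose $\eta>0$, $\delta>0$ and $\tau_0>0$ small, in that order. Implicit constants do not depend on $\delta$ or $\tau_0$, and $o(1)$ now refers to $\tau_0\to0$, uniformly in time. Define
\[
a_j=j+\eta(j^2-1)+\gamma(j-8)_+,\qquad a_j^*=\begin{cases}a_j,&j\le6,\\a_j+4,&j\ge7.\end{cases}
\]
Then $1<a_{j+1}-a_j<3/a$ for $1\le j\le N$.

Fix a small $R_0$ and a radial map $x_\flat$ that equals $Q_0$ for $R\le4R_0$, is a smooth embedding for $R>0$, and has $Dx_\flat=I$ on $\p\cB$. For radial maps gravity is local, and the boundary is noncharacteristic. So we can choose the Taylor series of $x_\flat$ at $R=1$ to make $(x_\flat,0)$ satisfy all compatibility conditions.

\begin{LEMMA}\label{l:data}
Let $\tau=\tau_0$, $\e=\tau^{1/a}$ and $\xi=0$. Let $\chi$ be a cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. There are smooth radial compatible data
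\[
x_0^*=x_\flat+\chi(R/R_0)(Q_\e-Q_0)+v_0,\qquad x_1^*=-\chi(R/R_0)\frac{Z_\e}{a\tau}+v_1
\]
with the following properties. The $v_i$ are supported in $R^3\le3\tau$, and $[v_i]_\varrho\lesssim\tau^{-i}(\varrho^3/\tau)^2(\e/\varrho)^{3/2}$. For $2\le j\le N+1$,
\begin{equation}\label{e:jets}
\sigma^{-3}|u_j(0)|+|\sD u_j(0)|\lesssim\begin{cases}\tau^{-j}(\e/\sigma)^{3/2},&\sigma^3\le\tau,\\(\sigma^3)^{\nu-\frac12-j},&\sigma^3\ge\tau.\end{cases}
\end{equation}
Moreover, $u_2(0)=0$ for $(3\tau)^{1/3}\le R\le2R_0$.
\end{LEMMA}

\begin{proof}
Call a smooth radial function a symbol of order $k$ if its $i$th derivatives are $O((1+R)^{k-i})$ for all $i$. For the moment let $\tau=\tau_0-t$ and $\e=\tau^{1/a}$. Insert
\[
\phi=\e^3\f(R/\e)\exp\sum_{n=1}^N(\e^3/\tau)^{2n}w_n(R/\e)
\]
into \eqref{e:rad} and expand in $(\e^3/\tau)^2$. This gives the equations
\[
(\p_s+3)(P'\p_sw_n)+zw_n=f_n,
\]
where $f_n$ depends on $w_1,\dots,w_{n-1}$ and vanishes at the origin. The first source is
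\[
f_1=a^{-2}\f^2\big((3-y)^2+y_s-a(3-y)\big).
\]
It has order $6-\frac32$, because the terms in $R^{-a}$ cancel. The homogeneous solutions decay at infinity, so the regular solution with $w_n(0)=0$ has the same order as $f_n$. By induction, $f_n$ and $w_n$ have order $6n-\frac32$. For $\sigma^3\lesssim\tau$, the error in \eqref{e:rad} is $O\big((\sigma^3/\tau)^{2N+2}(\e/\sigma)^{3/2}\big)$, and the same holds after applying $\sigma D$ and $\tau\p_t$.

Let $v_0$ and $v_1$ be the value and time derivative at $t=0$ of $\chi(R^3/\tau_0)(\phi X/R-Q_\e)$. When $u_j(0)$ is computed recursively from \eqref{e:rad}, each time derivative costs at most a factor $\sigma^{-3}$. So for $\sigma^3\le\tau$, the relative difference between $u_j(0)$ and $\p_t^j\phi$ is at most $\sigma^{-3j}$ times the error. This gives the first case of \eqref{e:jets}.

For $\sigma^3\ge\tau$, recall that $Q_\e$ is static and $Z_\e$ solves the linearized equation. So for $R\le2R_0$ and $j\ge2$, each term of $\sigma^{3j}u_j(0)$ contains a factor coming from $v_0$ or $\sigma^3v_1$, or at least two factors coming from $\sigma^3Z_\e/\tau$. The former have relative size $O((\sigma^3)^{\nu-1/2})$ and the latter $O((\sigma^3)^{1-a/3})$. Since $2(1-a/3)>\nu-\frac12$, the second case follows. For $R\ge2R_0$ all terms are bounded.
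\end{proof}

Once $\tau_0$ is fixed, we take $\mathcal U$ so small that perturbing the data changes each initial quantity used below by less than $\tau_0$.

\subsection{The Bootstrap Assumptions}
For a solution with data in $\mathcal U$, define
\[
\e(t)=\big(\min_\cB J\big)^{1/6},\quad\tau=\e^a,\quad\varpi(\sigma)=\frac\e\sigma+\tau^{2/5},\quad\mu_j=\tau^{\nu-a_j},\quad\tilde\mu_j=\tau^{2.44-a_j}.
\]
Note that $\tau^\nu=\e^{3/2}$. For parameters $\mathfrak p=(\e,\xi,O)$, put
\[
x_{\mathfrak p}=OQ_\e(\cdot-\xi)+x_\flat-Q_0,\qquad\Psi_{\mathfrak p}=\Psi_Q\big((\cdot-\xi)/\e\big).
\]
We assume that for each $t\in[0,t_1]$ there are $\xi(t)$ and $O(t)$, not necessarily continuous in $t$, such that
\begin{align}
\|(x-x_{\mathfrak p},\Psi-\Psi_{\mathfrak p})\|_\beta+|\xi|+|O-I|&\le\delta,\tag{B1}\\
\big[u_1+(a\tau)^{-1}OZ_\e(\cdot-\xi)\big]_\varrho&\le\delta\,\varpi(\varrho)/\tau&&(\e\le\varrho\le1),\tag{B2}\\
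\|u_{j+1}\|+\|\sD u_j\|&\le\mu_j&&(2\le j\le N),\tag{B3}\\
\|\sigma^3u_{j+1}\|+\|\sigma^3\sD u_j\|&\le\tilde\mu_j&&(5\le j\le N).\tag{B4}
\end{align}
In (B1) the potential is measured only for $\varrho\le R_0$. By Lemma \ref{l:data}, all four hold at $t=0$ with an extra factor $o(1)$. We will show that they imply the same bounds with an extra factor $C\delta+o(1)$.

\subsubsection{The Scale}
By (B1), the singular values of $Dx$ are comparable to $\sigma^2$, and Lemma \ref{l:grav} applies. Every minimum point of $J$ lies within $o(\e)$ of $\xi$. At such a point, (B2) gives $\p_t\log J=-(6+O(\delta))/(a\tau)$. So the Lipschitz function $\tau$ satisfies
\begin{equation}\label{e:tau}
\tau'=-1+O(\delta).
\end{equation}
Since $|\p_t\log J|\lesssim1/\tau$ everywhere, $\sigma\approx J^{1/6}$ changes by a bounded factor while $\tau$ is halved. Summing over such steps gives
\begin{equation}\label{e:mono}
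|\xi(t)-\xi(t')|\lesssim\e(t'),\qquad\sigma(t)\lesssim\sigma(t')\qquad(t'\le t).
\end{equation}
As $\sigma^3\sD=\sigma D$, we may integrate (B3) and (B4) in time to obtain
\begin{equation}\label{e:low}
\|u_j\|+\|\sigma^3\sD u_j\|\lesssim\begin{cases}1,&j=1,2,\\\tau^{2.43-a_j},&3\le j\le N.\end{cases}
\end{equation}

\subsubsection{Coercivity}
Let $B_t=\cV''(x(t))$. We claim that
\begin{equation}\label{e:coer}
c\|\sD u\|^2\le B_t(u,u)+C\|u\|^2,\qquad u\in H^1(\cB).
\end{equation}
Use \eqref{e:IMS} with a partition $\chi_1^2+\chi_2^2=1$ at $\sigma\approx R_0$. On the inner piece, $B_t$ differs from the form at $OQ_\e(\cdot-\xi)$ by $O(\delta)\|\sD u\|^2+O(\|u\|^2)$, and Proposition \ref{p:lin}(a) applies. On the outer piece, gravity is of lower order. There G\aa rding's inequality follows from strong ellipticity and, near $\p\cB$, from Korn's inequality.

Since $B_t(u_1,u_1)=-\int u_3\cdot u_1$, we deduce that
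\begin{equation}\label{e:u1}
\|\sD u_1\|\lesssim\mu_2^{1/2}\le\tau^{-3/10}.
\end{equation}

\subsection{Pointwise and Product Estimates}\label{ss:prod}
Differentiate the weak form of \eqref{e:Lag} $j\ge2$ times. For all $v\in H^1(\cB)$,
\begin{equation}\label{e:uj}
\int u_{j+2}\cdot v+B_t(u_j,v)+F_j(v)=0 .
\end{equation}
Here $F_j$ is a linear combination of the terms $\cV^{(k+1)}(x)(u_{i_1},\dots,u_{i_k},\cdot)$ with $k\ge2$, $i_1\ge\dots\ge i_k\ge1$ and $\sum i_l=j$. Writing $\dot B_t=\cV'''(x)(u_1,\cdot,\cdot)$, we have
\begin{equation}\label{e:Fj}
\p_tF_j=j\dot B_t(u_j,\cdot)+\mathcal E_j,
\end{equation}
where $\mathcal E_j$ consists of the terms with $\sum i_l=j+1$ other than $(j,1)$. The exponents satisfy
\begin{equation}\label{e:arith}
\begin{aligned}
\textstyle\sum_la^*_{i_l}&\le a_j^*&&\text{if }\textstyle\sum i_l=j,\\
a_{i_1}+\textstyle\sum_{l\ge2}a^*_{i_l}&\le1+a_j-\eta&&\text{if }\textstyle\sum i_l=j+1,\ (i_l)\ne(j,1).
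\end{aligned}
\end{equation}
Indeed, the quadratic part of $a_j$ supplies the gain $\eta$. Each index $i_l\ge7$ with $l\ge2$ costs $4$, and it gains at least $5\gamma$ from the part $\gamma(j-8)_+$.

\begin{LEMMA}\label{l:point}
We have $[u_1]_\varrho\lesssim\varpi/\tau$, and for $2\le i\le N-2$,
\[
[u_i]_\varrho\lesssim\tau^{-a_i^*}\big((\e/\varrho)^{3/2}+\tau^{0.42}\big).
\]
\end{LEMMA}

\begin{proof}
The first bound follows from (B2). For the second we use induction on $i$. Apply the $W^{2,4}$ estimate for the elliptic system \eqref{e:uj} on a slightly larger shell, rescaled to unit size. On shells that meet $\p\cB$ we use the estimate for the traction problem. By (B1), the constants are uniform.

The term $\sD u_i$ and the linear gravitational term contribute $\varrho^{-3/2}\mu_i=\tau^{-a_i}(\e/\varrho)^{3/2}$, by Lemma \ref{l:grav}. By the Sobolev inequality and \eqref{e:low}, the inertial term contributes
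\[
\varrho^3\langle u_{i+2}\rangle_\varrho\lesssim\varrho^{3/2}\big(\|u_{i+2}\|+\|\sigma Du_{i+2}\|\big)\lesssim\tau^{0.42-a_i^*}.
\]
The elastic products contribute $\tau^{-a_i^*}\varpi^2$ by \eqref{e:arith}, since $W^{1,4}$ is an algebra. So do the gravitational products, because $\int|\triangle x|^{-2}\dd X'\lesssim\sigma^{-3}$ and the bounds for $l<i$ give
\begin{equation}\label{e:quot}
|\triangle u_l|\lesssim\tau^{-a_l^*}\varpi(\sigma_+)|\triangle x| .
\end{equation}
This closes the induction.
\end{proof}

\begin{LEMMA}\label{l:prod}
Let $\sum i_l=j+1$ with $2\le j\le N$ and $k\ge2$, and put $\Pi=\tau^{-\sum_{l\ge2}a^*_{i_l}}\varpi^{k-1}|\sD u_{i_1}|$. Then $\|\Pi\|\lesssim\mu_j/\tau$, and $\|\Pi\|=o(\mu_j/\tau)$ unless $(i_l)=(j,1)$. If $j\ge4$, then $\|\sigma^3\Pi\|=o(\tilde\mu_j/\tau)$ in all cases.
\end{LEMMA}

\begin{proof}
If $i_1\ge2$, the unweighted bounds follow from (B3) and \eqref{e:arith}. If $i_1=1$, then $k\ge3$, and Lemma \ref{l:point} and \eqref{e:u1} give
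\[
\|\varpi^2\sD u_1\|\lesssim\tau^{\nu-1}+\tau^{4/5-3/10}\lesssim\tau^{\nu-1}.
\]
For the weighted bound it suffices to show that $\|\sigma^3\varpi^{k-1}\sD u_{i_1}\|\lesssim\tau^{2.45-a_{i_1}}$. We use \eqref{e:low} and $1/a+\nu>2.45$. If $i_1\ge3$, the left side is $\lesssim\e\mu_{i_1}+\tau^{2.83-a_{i_1}}$. If $i_1=2$, then $k\ge3$, and it is $\lesssim\e\mu_2+\tau^{4/5}$. If $i_1=1$, then $k\ge5$, and it is $\lesssim\e^3/\tau+\tau^{8/5}$.
\end{proof}

Let $\|\cdot\|_*$ be the norm dual to $\|\sD\cdot\|$. Lemmas \ref{l:grav}, \ref{l:point} and \ref{l:prod}, with \eqref{e:quot}, give
\begin{equation}\label{e:src}
\|\mathcal E_j\|_*=o(\mu_j/\tau)\quad(j\ge2),\qquad\|F_j\|_*\lesssim\mu_{j-1}/\tau=o(\mu_j)\quad(j\ge3),
\end{equation}
\begin{equation}\label{e:Bdot}
|\dot B_t(u,v)|\lesssim\tau^{-1}\|\varpi^{1/2}\sD u\|\,\|\varpi^{1/2}\sD v\| .
\end{equation}

\subsection{The Motion of the Core}\label{ss:core}
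We now improve (B2). Fix $t$, and put $\vartheta=\e^{\beta/4}$ and $\varrho_1=\e/\vartheta$, evaluated at time $t$. Consider the window
\[
\mathcal I(t)=\{t'\in[0,t]:\tau(t')\le4\tau(t)\}.
\]

\subsubsection{The Parameters Are Almost Affine}
Place the origin at $\xi(t)$. By (B1), \eqref{e:logJ} and \eqref{e:mono}, for $|X|\approx\varrho_1$ and $t'\in\mathcal I(t)$,
\[
\log J(t',X)=\log(3c_0^3|X|^6)-6\frac{\xi(t')\cdot X}{|X|^2}+c_2\frac{\tau(t')}{|X|^a}+O(\vartheta^{3/2}).
\]
By Lemma \ref{l:point}, $|\p_t^2\log J|\lesssim\tau^{-2-3\eta}\vartheta^{3/2}$ there. So $\log J$ is within $O(\tau^{-3\eta}\vartheta^{3/2})$ of its linear Taylor polynomial in time at the left endpoint of the window. Average over the shell against $1$ and $X/|X|$. Since $\frac32-a>0.48$, we obtain affine functions $\hat\tau$ and $\hat\xi$ with
\begin{equation}\label{e:affine}
|\tau-\hat\tau|\lesssim\tau\vartheta^{2/5},\qquad|\xi-\hat\xi|\lesssim\e\vartheta^{2/5}\qquad\text{on }\mathcal I(t).
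\end{equation}

If $0\in\mathcal I(t)$, Lemma \ref{l:data} shows that their slopes are $-1+O(\vartheta^{2/5})$ and $O(\vartheta^{2/5}\e/\tau)$. Otherwise, compare with the window that ends when $\tau$ is twice as large. The two windows overlap for a time comparable to $\tau$, so the slopes differ by $O(\vartheta^{2/5})$ and $O(\vartheta^{2/5}\e/\tau)$.

We sum these differences over dyadic values of $\tau$. The first series decreases geometrically. The second increases geometrically, because $\beta<a-1$, and so is dominated by its last term. Hence
\[
\hat\tau'=-1+o(1),\qquad|\xi(t')-\xi(t)|\lesssim\e\vartheta^{2/5}\quad\text{on }\mathcal I(t).
\]
On the same shell, $\sD x=O\,\sD Q_0$ up to an error of size $\vartheta$, and $|\sD u_1|\lesssim\vartheta/\tau$. Therefore $|O(t')-O(t)|\lesssim\vartheta$ on the window. Summing over windows and using \eqref{e:mono},
\begin{equation}\label{e:drift}
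|\xi|+|O-I|=o(1).
\end{equation}

\subsubsection{The Velocity}
Let $g(t')=x(t')-O(t)Q_{\hat\e(t')}(\cdot-\xi(t))$, where $\hat\e=\hat\tau^{1/a}$. For $\varrho\le\varrho_1$, we have shown that $[g]_\varrho\lesssim\vartheta^{2/5}$ and $[g_{tt}]_\varrho\lesssim\tau^{-2-3\eta}$ on the window. A difference quotient with step $\tau\vartheta^{1/5}$ gives $[g_t(t)]_\varrho\lesssim\vartheta^{1/6}/\tau$. So (B2) holds with $o(1)$ in place of $\delta$ for $\varrho\le\e\vartheta^{-1/7}$. If $t$ is smaller than the step, the same conclusion follows from the initial data and the bound on $u_2$.

For $\varrho\ge\e\vartheta^{-1/7}$, let $t'$ be the first time at which $\e(t')\le\varrho$. Then $[u_1(t')]_\varrho\lesssim\varrho^{-a}$, by Lemma \ref{l:point} or Lemma \ref{l:data}. By \eqref{e:mono}, $\sigma\approx\varrho$ on this shell throughout $[t',t]$. Integrating the bound on $u_2$ gives
\[
[u_1(t)]_\varrho\lesssim\varrho^{-a(1+3\eta)}+\tau^{-0.59}\le\tau^{-1}\big(\tau^{-3\eta}(\e/\varrho)^a+\tau^{0.41}\big)=o(\varpi/\tau).
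\]
The last step uses $a>1$ and the smallness of $\eta$. Also $[Z_\e]_\varrho\lesssim(\e/\varrho)^a=o(\varpi)$ there. Thus (B2) holds everywhere with $o(1)$ in place of $\delta$.

\subsection{The Shape of the Core}\label{ss:shape}
Next we improve (B1). Let $\mathbf w=(x-x_{\mathfrak p},\Psi-\Psi_{\mathfrak p})$. Integrating $[u_1]_\varrho\lesssim\varpi/\tau$ shows that $[x(t)-x(0)]_\varrho=o(1)$ for each fixed $\varrho>0$. By dominated convergence in Newton's integral and interior elliptic estimates, the same holds for $\Psi$ when $\varrho\approx R_0$. With \eqref{e:drift}, it follows that the shells $\varrho\ge R_0/8$ contribute $o(1)$ to $\|\mathbf w\|_\beta$.

By the Sobolev inequality and \eqref{e:low} with $j=3$,
\[
\varrho^3\langle u_2(t)-u_2(0)\rangle_\varrho\lesssim\varrho^{3/2}\int_0^t\tau^{-0.58}\dd t'=o(\varrho^{3/2}).
\]
By Lemma \ref{l:data}, $u_2(0)$ is also $o(1)$ on $R\le2R_0$, in the norm on the right side of Proposition \ref{p:lin}(d).

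Subtract from $\mathbf w$ its mean on the shell $\varrho=R_0$, and multiply by a cutoff at $\sigma\approx R_0$. Apply Proposition \ref{p:lin}(d), rotated, translated and rescaled to $\mathfrak p$; both sides scale in the same way. In \eqref{e:local}, the inertial term and the cutoff errors are $o(1)$, and the quadratic remainder is $O(\delta^2)$. So $\mathbf w$ is within $C\delta^2+o(1)$ of an element $\mathbf k\in\mathcal N$ of norm $O(\delta)$.

This $\mathbf k$ corresponds to changes of size $O(\delta\e^\beta)$ in $\log\e$, $\xi/\e$ and $O$. We make these changes, at a quadratic cost $O(\e^\beta)$. Evaluating $\min J$ shows that the new value of $\e$ differs from $\e(t)$ by a relative amount $(C\delta^2+o(1))\e^\beta$, so we may change it back. Hence (B1) holds with $C\delta^2+o(1)$ in place of $\delta$. The improved form of (B2) is unaffected.

\subsection{Energy Estimates}\label{ss:energy}
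Put $E_j=\|u_{j+1}\|^2+B_t(u_j,u_j)+2F_j(u_j)$. By \eqref{e:uj} and \eqref{e:Fj},
\begin{equation}\label{e:Ej}
E_j'=(2j+1)\dot B_t(u_j,u_j)+2\mathcal E_j(u_j).
\end{equation}
For $j=N$, this and the identities below are justified by mollification in time. By \eqref{e:Bdot}, the first term on the right could be as large as $\mu_j^2/\tau$. We must improve on this in the core.

We use the rescaled functions
\[
U_j(X)=\e^{-3/2}\mu_j^{-1}O^Tu_j(t,\xi+\e X),
\]
normalized by subtracting their mean on the unit ball. They satisfy $\|\sD U_j\|\le1$. Along any sequence of solutions and times with $\tau_0\to0$, the rescaled deformations converge to $Q$ in $C^1_{\rm loc}$, up to constants. So the rescaled forms converge to $B$ when one argument is supported in a fixed ball. The distant part of the gravitational term is uniformly small by \eqref{e:Hardy0}.

\subsubsection{The Orders $2\le j<N$}
We claim that
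\begin{equation}\label{e:nocore}
\|\varpi^{1/2}\sD u_j\|=o(\mu_j).
\end{equation}
Rescale \eqref{e:uj} and take test functions supported in a fixed ball. The inertial term is $O(\e^3\mu_{j+1}/\mu_j)=o(1)$, because $a_{j+1}-a_j<3/a$. The term $F_j$ is $o(1)$ by \eqref{e:src} if $j\ge3$. If $j=2$, it is $O(\tau^{\nu-2}/\mu_2)=o(1)$, by the pointwise bound on $u_1$.

Any weak limit $U$ of the $U_j$ therefore satisfies $B(U,\cdot)=0$, and it vanishes by Proposition \ref{p:lin}(a). So $U_j\to0$ in $L^2_{\rm loc}$. Test with $\chi^2U_j$, and use \eqref{e:IMS} and Proposition \ref{p:lin}(a) again. This gives $DU_j\to0$ in $L^2_{\rm loc}$. Since $\varpi$ is small outside large rescaled balls, \eqref{e:nocore} follows.

Now \eqref{e:Fj} gives $\|\p_tF_2\|_*=o(\mu_2/\tau)$. By \eqref{e:mono}, the dual norm at time $t$ is controlled by the dual norm at any earlier time. Since $\|F_2(0)\|_*\lesssim\tau_0^{\nu-2}$, integration gives $\|F_2\|_*=o(\mu_2)$.

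Likewise, \eqref{e:Ej} gives $E_j'=o(\mu_j^2/\tau)$. Since $a_j>\nu$, it follows that $E_j=o(\mu_j^2)$. As $\|u_j\|=o(\mu_j)$, \eqref{e:coer} improves (B3) by a factor $o(1)$.

\subsubsection{The Order $N$}
At top order we cannot exclude waves inside the core. We show that they either leave it or gain energy at a limited rate. Let
\[
\Lambda(t)=\big\|(1+|X|)^{-4}U_N\big\| .
\]
By \eqref{e:Hardy0}, this seminorm is compact on $\mathcal H$.

\begin{LEMMA}\label{l:top}
For every $\delta'>0$ there is $C$ such that, for small $\tau_0$,
\begin{equation}\label{e:blue}
\tau\dot B_t(u_N,u_N)\le\theta B_t(u_N,u_N)+(\delta'+C\Lambda^2)\mu_N^2 .
\end{equation}
Moreover, on every time interval, $\int\Lambda^2\dd t/\tau\le o(1)\big(1+\int\mathrm dt/\tau\big)$.
\end{LEMMA}

\begin{proof}
If \eqref{e:blue} fails, it fails along a sequence with $\tau_0\to0$ and $\Lambda\to0$. Take a partition $\chi_1^2+\chi_2^2=1$ at rescaled radius $R_1$, with $\chi_1$ compactly supported. By \eqref{e:IMS} and its analogue for $\tau\dot B_t$, both rescaled forms split into their values on $\chi_1U_N$ and $\chi_2U_N$, up to $o(1)$.

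On the outer piece, $\tau\dot B_t\le C/R_1+o(1)$ by \eqref{e:Bdot}. Also $B_t\ge-o(1)$ there. This follows from \eqref{e:coer}, since in the original variables the outer piece differs from a constant by $O(\mu_{N-1}+\e^3\mu_N)=o(\mu_N)$ in $L^2$.

On the inner piece, $\tau\dot B_t\to-a^{-1}\p B$, by the improved form of (B2). Proposition \ref{p:lin}(b) then gives $\tau\dot B_t\le\theta B_t+o(1)$. For large $R_1$ this is a contradiction.

For the second claim, fix $T_1$. Consider time intervals of length $T_1\e^3$, rescaled by $\e^3$ with frozen parameters. By \eqref{e:uj} and \eqref{e:src}, any weak limit of $U_N$ solves the linear wave equation associated with $B$, with bounded norm in $\mathcal H\times L^2$. By compactness, $\Lambda$ converges uniformly on the interval.

The generator of this unitary group has no eigenvectors, by Proposition \ref{p:lin}(a) and (c). The RAGE theorem \cite[Section 5.4]{CFKS} states that the time averages of a compact operator, conjugated by such a group, tend to zero in operator norm. So the mean of $\Lambda^2$ over these intervals is as small as we like if $T_1$ is large and $\tau_0$ is small. Since $T_1\e^3=o(\tau)$, the claim follows.
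\end{proof}

We also need equipartition of energy. By \eqref{e:uj},
\[
\frac{\mathrm d}{\mathrm dt}\int u_N\cdot u_{N+1}=E_N-2B_t(u_N,u_N)+o(\mu_N^2),
\]
and $|\int u_N\cdot u_{N+1}|\le\mu_{N-1}\mu_N=o(\tau\mu_N^2)$. So in integrals against $\mathrm dt/(\tau\mu_N^2)$, we may replace $2B_t(u_N,u_N)$ by $E_N$, with an error $o(1)(1+\int\mathrm dt/\tau)$.

Put $\mathcal Y=E_N/\mu_N^2$, which is at least $-o(1)$ by \eqref{e:coer}. By \eqref{e:Ej},
\[
\tau\mathcal Y'=2(a_N-\nu)\tau'\mathcal Y+(2N+1)\,\tau\dot B_t(u_N,u_N)/\mu_N^2+o(1).
\]
Using Lemma \ref{l:top}, equipartition, \eqref{e:tau} and \eqref{e:N}, we obtain
\[
\mathcal Y(t)-\mathcal Y(t')\le-\int_{t'}^t(\mathcal Y-\delta_1)\frac{\mathrm dt''}\tau+\delta_1\qquad(t'<t)
\]
for some $\delta_1=o(1)$, and we may assume $\mathcal Y(0)\le\delta_1$. Taking for $t'$ the last time before $t$ at which $\mathcal Y\le\delta_1$ gives $\mathcal Y(t)\le2\delta_1$. By \eqref{e:coer}, this improves (B3) for $j=N$.

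\subsubsection{The Weighted Estimates}
Fix $t$ and $5\le j\le N$, and freeze the weight $b=\sigma(t)^3$. At earlier times \eqref{e:mono} gives $b\lesssim\sigma^3$ and $|\sD b|\lesssim1$. Write
\[
\p_t^jDW(Dx)=\mathsf A\,Du_j+\mathsf S_j,\qquad\mathsf A=D^2W(Dx).
\]
Test \eqref{e:uj} with $b^2u_{j+1}$, treating all of gravity as a force. The energy
\[
\tilde E=\int b^2\big(|u_{j+1}|^2+\mathsf ADu_j\cdot Du_j+2\mathsf S_j\cdot Du_j\big)
\]
satisfies
\begin{align*}
\tilde E'={}&\int b^2\big(\p_t\mathsf A\,Du_j+2\p_t\mathsf S_j\big)\cdot Du_j\\
&-2\int(\mathsf ADu_j+\mathsf S_j)\cdot(u_{j+1}\otimes Db^2)-2\int b^2u_{j+1}\cdot\p_t^jg[x].
\end{align*}
The first integral is $o(\tilde\mu_j^2/\tau)$, by Lemma \ref{l:prod}. The other two are $O(\mu_j\tilde\mu_j)$, by Lemmas \ref{l:grav} and \ref{l:prod}. This is also $o(\tilde\mu_j^2/\tau)$, since $\nu>1.44$. Hence $\tilde E(t)=o(\tilde\mu_j^2)$.

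The term of $\tilde E$ that contains $\mathsf S_j$ is $o(\tilde\mu_j^2)$, by Lemma \ref{l:prod} with $j-1$ in place of $j$. At time $t$, G\aa rding's inequality on each shell gives
\[
c\|\sigma^3\sD u_j\|^2\le\int b^2\mathsf ADu_j\cdot Du_j+C\|u_j\|^2 .
\]
Since $\|u_j\|\le\mu_{j-1}=o(\tilde\mu_j)$, this improves (B4).

\subsection{Conclusion}
For small $\delta$ and $\tau_0$, all four assumptions have been strictly improved. By continuity, they hold on the whole lifespan $[0,T)$. By \eqref{e:tau}, $T\le2\tau_0$. If $\tau$ did not tend to zero, then (B1), (B3), \eqref{e:coer} and Lemma \ref{l:point} would allow us to continue the solution, by Section \ref{ss:local}. So $\tau\to0$ as $t\to T$.

The slopes $\hat\tau'$ in Section \ref{ss:core} have summable increments, so they converge to a limit $-c_3<0$. By \eqref{e:affine}, $\tau=(c_3+o(1))(T-t)$. Since $\max\rho=\tau^{-6/a}$, this proves (1).

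The increments of $\xi$ and $O$ are summable as well, and (2) follows from (B1). Finally, $\varpi/\tau$ is integrable in time, uniformly away from $\xi(T)$. So $x(t)$ converges in $C^1_{\rm loc}$ there. Passing to the limit in (2) shows that the final density is asymptotic to that of $Q_0$, which is $1/(3c_0r^2)=3P(3)/(4\pi r^2)$. This proves (3) and completes the proof of Theorem \ref{t:main}. \qed

\end{document}
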